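# ISOMORPHISMS OF AUTOMORPHISM GROUPS OF POLYNOMIAL ALGEBRAS AND RATIONAL FUNCTION FIELDS

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** We prove that, over *any* field $K$ of characteristic zero, the algebra $K[x_1,\dots,x_n]$, $n\ge2$, is determined among all affine domains by its abstract automorphism group. The same holds for every algebra $R[x,y]$, where $R$ is an affine domain. We also prove a birational version: over $\mathbb Q$, a number field or $\overline{\mathbb Q}$, a geometrically integral variety is rational of dimension $n\ge 2$ if and only if its group of birational transformations is isomorphic to the Cremona group of rank $n$.

Such characterizations, with no assumption on the dimension of the unknown variety, were known over uncountable algebraically closed fields. We replace uncountability by an inequality for the degrees of products of commuting birational maps.

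## 1. INTRODUCTION

We study how much of a commutative algebra can be recovered from its automorphism group, regarded as an abstract group. All fields in this paper have characteristic zero. An *affine domain* is a finitely generated commutative algebra without zero divisors.

Our main result is the following (Theorem 3.2). Let $A=R[x,y]$, where $R$ is an affine domain over a field $K$, and let $B$ be an affine domain over a field $L$. *Every group isomorphism $\theta:\operatorname{Aut}_KA\to\operatorname{Aut}_LB$ yields a ring isomorphism $\sigma:A\to B$, and $\theta(g)=\sigma g\sigma^{-1}$ for every automorphism $g$ preserving $R[x]$ or $R[y]$.* For $A=K[x_1,\dots,x_n]$ this formula therefore holds on the whole tame subgroup. Nothing is assumed about the dimension or the singularities of $B$, and the two variables cannot be replaced by one. In the same way, the automorphism group of a field $P(x,y)$ determines this field (Theorem 4.1). This gives a group-theoretic criterion for rationality over $\mathbb Q$ (Corollary 4.5).

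The question comes from B. Plotkin's problems on automorphisms of endomorphism semigroups of free algebras, which arose in universal algebraic geometry. Berzins [3] showed that all automorphisms of $\operatorname{End}K[x_1,\dots,x_n]$ are semi-inner when $K$ is infinite, and Belov-Kanel and Lipyanski [2] removed the restriction on $K$. Andrist and Kraft [1] recovered an affine variety containing a line, over an algebraically closed field, from its endomorphism semigroup. These proofs use endomorphisms of rank zero and one. Our theorem shows that the invertible endomorphisms already determine the algebra.

For groups, much is known over large fields. Déserti [11] described the automorphisms of $\operatorname{Aut}\mathbb C[x,y]$. Kraft and Stampfli [14] proved that automorphisms of $\operatorname{Aut}\mathbb C[x_1,\dots,x_n]$ are semi-inner on the tame subgroup; see also [13]. The closest result to ours is that of Cantat, Regeta and Xie [7]: over an uncountable algebraically closed field, of any characteristic, $\operatorname{Aut}\mathbb A^n$ determines $\mathbb A^n$ among connected affine varieties. Spherical varieties are treated in [18]. On the birational side, Cantat [4] characterized complex rational varieties among varieties of the same dimension. Regeta, Urech and van Santen [17] removed the assumption on the dimension, again over uncountable algebraically closed fields, and complex ruled varieties are treated in [9]. To our knowledge, Theorem 3.2 for general $R$ is new even over $\mathbb C$.

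Uncountability enters these characterizations because an uncountable group of automorphisms contains infinitely many elements of the same degree, which produces algebraic families. Over $\mathbb Q$ or $\overline{\mathbb Q}$ all the groups are countable, and $\operatorname{Aut}_LB$ could a priori contain no algebraic subgroup of positive dimension. The $p$-adic method of Cantat and Xie [8] applies to countable groups, but its rigidity conclusions concern varieties of small dimension.

Our substitute is Proposition 2.3. Roughly speaking, on a variety of dimension $d$, only $d$ factors contribute to the degree of a product of commuting maps of slow growth. It follows that a relation $tut^{-1}=u^q$, with $q$ large compared with the degree of $t$, forces the degrees of the powers of $u$ to grow very slowly. The group $\operatorname{Aut}\mathbb Q[x,y]$ contains such relations with $t$ fixed and $q$ arbitrarily large.

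Several ingredients are borrowed. Siu's inequality was applied to degrees by Dang [10]. The link between distortion and degree growth is studied in [6]. The linear algebra step in Proposition 2.5 is due to Urech [19], and the use of property (T) in Section 4 to Cantat and Cornulier [5]. Commutative unipotent subgroups are used in a similar way in [7, 11, 14, 18].

## 2. ON THE DEGREES OF COMMUTING AUTOMORPHISMS

**2.1. The norm of an automorphism.** Let $F$ be a finitely generated extension of $L$ of transcendence degree $d\ge1$. A *class* is a real numerical Cartier divisor class on a normal projective model of $F$. We identify a class with its pullbacks to higher models. The group $\operatorname{Aut}_LF$ acts linearly on classes and preserves nefness, bigness and intersection numbers. We write $\alpha\le\beta$ if
$$(\beta-\alpha)\cdot\gamma_1\cdots\gamma_{d-1}\ge0\quad\text{for all nef }\gamma_1,\dots,\gamma_{d-1}.$$
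This preorder is invariant, and products of nef classes are monotone with respect to it.

Siu's theorem [15, Theorem 2.2.15] says that the difference $\beta-\alpha$ of nef classes is big if $\beta^d>d\,\alpha\cdot\beta^{d-1}$. Hence
$$\alpha\le\frac{d\,(\alpha\cdot\beta^{d-1})}{\beta^d}\,\beta\qquad(\alpha\text{ nef},\ \beta\text{ nef and big}).\tag{2.1}$$
This is a homogeneous inequality between intersection numbers. It can be checked on a geometric component of a model, so $L$ need not be algebraically closed.

**Definition 2.1.** Fix a nef and big class $H$. The *norm* $\|g\|$ of $g\in\operatorname{Aut}_LF$ is the least $\lambda$ such that $gH\le\lambda H$. The *growth exponent* of $g$ is
$$\omega(g)=\limsup_{|m|\to\infty}\frac{\log\|g^m\|}{\log|m|}.$$

We have $\|gh\|\le\|g\|\,\|h\|$, and $\|g\|\ge1$ because $(gH)^d=H^d$. By (2.1), the norm agrees up to bounded factors with the usual degree $gH\cdot H^{d-1}$, and a change of $H$ changes it by a bounded factor. Thus $\omega(g)$ is independent of $H$ and invariant under conjugation.

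**2.2. Products of commuting automorphisms.** The first lemma imitates the choice of a simplex of maximal volume in a convex body. Put $c=2(d+1)^d$.

**Lemma 2.2.** *Let $S$ be a nonempty set of nef and big classes, all bounded above by one multiple of $H$. There are $\alpha_1,\dots,\alpha_d\in S$, not necessarily distinct, such that*
$$\alpha\le c(\alpha_1+\dots+\alpha_d)\quad\text{for all }\alpha\in S.$$

*Proof.* The supremum $v$ of $(\alpha_1+\dots+\alpha_d)^d$ over all $d$-tuples in $S$ is finite and positive. Choose a tuple whose sum $\beta$ satisfies $\beta^d\ge v/2$. A product of $d$ members of $S$ is at most the $d$-th power of their sum, hence at most $v$. For $\alpha\in S$ we obtain
$$d\,\alpha\cdot\beta^{d-1}\le(\alpha+\beta)^d\le(d+1)^dv\le c\,\beta^d.$$
Now apply (2.1). $\square$

**Proposition 2.3.** *Let $g_1,\dots,g_r\in\operatorname{Aut}_LF$ commute. Suppose that $\mu,N\ge1$ and*
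$$\|g_i^m\|\le\mu\,2^{|m|/N}\quad\text{for all }i\text{ and all }m\in\mathbb Z.$$
*Then*
$$\|g_1^{m_1}\cdots g_r^{m_r}\|\le(cd)^r\mu^d\,2^{(|m_1|+\dots+|m_r|)/N}.$$

Submultiplicativity alone would give $\mu^r$ in place of $(cd)^r\mu^d$.

*Proof.* For $\mathbf m\in\mathbb Z^r$ put $g^{\mathbf m}=\prod g_i^{m_i}$ and $w(\mathbf m)=2^{-\sum|m_i|/N}$. Note that
$$w(\mathbf m)\,w(\mathbf m')\le w(\mathbf m+\mathbf m').\tag{2.2}$$
For $I\subseteq\{1,\dots,r\}$ let $S_I$ be the set of classes $w(\mathbf m)g^{\mathbf m}H$ with $\mathbf m$ supported in $I$. Let $\mu_I$ be the least number such that all members of $S_I$ are $\le\mu_IH$. Then $\mu_I\le\mu^{|I|}$. It therefore suffices to show that
$$\mu_I\le cd\,\max_{j\in I}\mu_{I\setminus\{j\}}\quad\text{whenever }|I|>d.\tag{2.3}$$

Apply Lemma 2.2 to $\bigcup_{j\in I}S_{I\setminus\{j\}}$. We obtain classes $\alpha_k\in S_{I\setminus\{j_k\}}$, $1\le k\le d$. Since $|I|>d$, there is an index $i\in I$ different from all the $j_k$. Every member of $S_I$ has the form $2^{-|m|/N}g_i^m\alpha$ with $\alpha\in S_{I\setminus\{i\}}$, and
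$$2^{-|m|/N}g_i^m\alpha\le c\sum_{k=1}^d2^{-|m|/N}g_i^m\alpha_k.$$
The index $i$ belongs to $I\setminus\{j_k\}$. By commutativity and (2.2), the $k$-th summand is bounded above by a member of $S_{I\setminus\{j_k\}}$, hence by $\mu_{I\setminus\{j_k\}}H$. This proves (2.3). $\square$

**2.3. Automorphisms conjugate to their powers.**

**Theorem 2.4.** *Let $t,u\in\operatorname{Aut}_LF$ satisfy $tut^{-1}=u^q$, where $q\ge2$. Put $T=\max(\|t\|,\|t^{-1}\|)$. Then*
$$\omega(u)\le\frac{4d\log T}{\log q}.$$

*Proof.* If $m=m_0+qm'$ with $|m_0|<q$ and $|m'|\le|m|/q$, then $u^m=u^{m_0}tu^{m'}t^{-1}$. Iterating this identity shows that $\omega(u)$ is finite. Fix $a>\omega(u)$. Then $\|u^m\|\le C_1(1+|m|)^a$ for all $m$ and some constant $C_1$.

Put $r=2d$. For $k\ge1$ put $N=q^k$ and consider the commuting elements
$$g_j=u^{N^j}=t^{jk}ut^{-jk},\qquad 0\le j<r.$$
Since $1+|m|\le N(1+|m|/N)$, we have
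$$\|g_j^m\|\le C_1T^{2rk}(1+|m|)^a\le C_2T^{2rk}N^a\,2^{|m|/N},$$
where $C_2$ does not depend on $k$. Every integer $m$ with $|m|<N^r$ can be written as $\sum_{j<r}m_jN^j$ with $|m_j|<N$. Proposition 2.3 gives
$$\|u^m\|\le C_3\,(T^{2rk}q^{ak})^d\quad\text{for }|m|<q^{rk},$$
with $C_3$ independent of $k$. Taking for each $m$ the least admissible $k$, we find
$$\omega(u)\le\frac{2d\log T}{\log q}+\frac{da}{r}=\frac{2d\log T}{\log q}+\frac a2.$$
Let $a$ tend to $\omega(u)$. $\square$

An automorphism $g$ of an affine domain $B$ over $L$ is *locally finite* if each element of $B$ lies in a finite-dimensional $g$-invariant subspace. It is *unipotent* if $g-1$ is locally nilpotent.

**Proposition 2.5.** *For every $t\in\operatorname{Aut}_LB$ there is $q_0$ with the following property. If $u\in\operatorname{Aut}_LB$ and $tut^{-1}=u^q$ with $q\ge q_0$, then some positive power of $u$ is unipotent.*

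*Proof.* We may assume $d=\dim B\ge1$, since otherwise the group is finite. Let $X$ be the normalization of a projective closure of $\operatorname{Spec}B$. Let $H$ be the pullback of the hyperplane at infinity; it is ample. Choose $q_0>T^{4d^2}$. By Theorem 2.4, $\omega(u)<1/d$.

For $f\in B$ let $[f]$ be the class of its polar divisor on a model where $f$ is a morphism to $\mathbb P^1$. This class is nef, so $[f]\le C_fH$ by (2.1). By the projection formula, the polar divisor of $u^m(f)$ on $X$ has degree
$$u^m[f]\cdot H^{d-1}\le C_f\|u^m\|H^d.$$
It is supported on $H$, because $u^m(f)\in B$. Hence $f,u(f),\dots,u^N(f)$ lie in $H^0(X,bH)$ for some $b=O(\max_{0\le m\le N}\|u^m\|)$. This space has dimension $O(b^d)=o(N)$. So these elements are linearly dependent for large $N$, and $u$ is locally finite.

Let $\Lambda\subset\overline L^{\,*}$ be the group generated by the eigenvalues of $u$ on $B$. It is generated by the eigenvalues on a finite-dimensional invariant subspace that generates $B$, so it is finitely generated. Since $u$ and $u^q$ are conjugate, $\Lambda=\Lambda^q$. Thus $\Lambda$ is finite, and $u^{|\Lambda|}$ is unipotent. $\square$

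## 3. ISOMORPHISMS OF THE GROUP $\operatorname{Aut}R[x,y]$

**3.1. Statement of the theorem.** Let $R$ be an affine domain over $K$, and let $A=R[x,y]$.

**Definition 3.1.** We denote by $\operatorname{Tr}A$ the subgroup of $\operatorname{Aut}_KA$ generated by the stabilizer of the subalgebra $R[x]$ and the stabilizer of the subalgebra $R[y]$.

If $R$ is a polynomial algebra, then $\operatorname{Tr}A$ contains all tame automorphisms of $A$.

**Theorem 3.2.** *Let $B$ be an affine domain over $L$, and let $\theta:\operatorname{Aut}_KA\to\operatorname{Aut}_LB$ be an isomorphism of abstract groups. Then there is a ring isomorphism $\sigma:A\to B$ such that*
$$\theta(g)=\sigma g\sigma^{-1}\quad\text{for all }g\in\operatorname{Tr}A.$$
*If $K$ and $L$ are algebraically closed in $A$ and $B$, respectively, then $\sigma(K)=L$, that is, $\sigma$ is semi-linear.*

**3.2. Translations.**

**Definition 3.3.** An automorphism $g$ of a field $F$ is a *translation* if $F=M(s)$, where $s$ is transcendental over $M$, $g$ fixes $M$ pointwise, and $g(s)=s+1$.

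In this situation $M$ is the fixed field of $g$. We use the following standard facts [12, Chapters 1 and 2]. If $g\ne1$ is a unipotent automorphism of an affine domain $B$, then $\xi=\log g$ is a locally nilpotent derivation. Its kernel on $\operatorname{Frac}B$ is $M=\operatorname{Frac}(\ker\xi)$. There is $s\in\operatorname{Frac}B$ with $\xi(s)=1$ and $B\subseteq M[s]$. In particular, $g$ is a translation of $\operatorname{Frac}B$. For every $b\in\ker\xi$, the map $\exp(b\xi)$ is an automorphism of $B$.

**Lemma 3.4.** *Let $G=\operatorname{Aut}_KP[x]$ for a $K$-domain $P$, or $G=\operatorname{Aut}_KP(x)$ for a field $P\supseteq K$. Let $U$ consist of the $P$-automorphisms $x\mapsto x+a$, $a\in P$. Then $U$ is the largest abelian normal subgroup of the centralizer of $x\mapsto x+1$ in $G$.*

*Proof.* An element $\gamma$ of the centralizer preserves $P$ and sends $x$ into $x+P$. It acts by conjugation on $U\cong P$ through its restriction $\bar\gamma$ to $P$. So $U$ is normal.

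Suppose that $\gamma$ lies in an abelian normal subgroup. Then it commutes with its commutators with $U$, which means that $(\bar\gamma-1)^2=0$. Thus $\bar\gamma^m(a)=a+mb$, where $b=\bar\gamma(a)-a$. Applying the same fact to $a^2$, we see that $(a+mb)^2$ has degree at most one in $m$. Hence $b=0$ for all $a$, and $\gamma\in U$. $\square$

For $a\in R[y]$ let $e_1(a)$ be the $R[y]$-automorphism $x\mapsto x+a$ of $A$. For $a\in R[x]$ let $e_2(a)$ be the $R[x]$-automorphism $y\mapsto y+a$. These automorphisms form groups $U_1$ and $U_2$. In the rest of this subsection $\theta$ is as in Theorem 3.2.

**Lemma 3.5.** *The automorphisms $\theta(e_1(1))$ and $\theta(e_2(1))$ are unipotent.*

*Proof.* Let $\mathcal P$ be the set of $a\in\mathbb Q[y]$ for which $\theta(e_1(a))$ is unipotent. It is an additive group, since products of commuting unipotent automorphisms are unipotent. Conjugating by rational scalings of $x$ and by $e_2(1)$, we see that $\mathcal P$ is a $\mathbb Q$-subspace stable under $a(y)\mapsto a(y+1)$.

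Let $t$ be the scaling $y\mapsto2y$. Then
$$t\,e_1(y^j)\,t^{-1}=e_1(y^j)^{2^j}.\tag{3.1}$$
Proposition 2.5, applied to the fixed element $\theta(t)$, shows that $y^j\in\mathcal P$ for large $j$. The $j$-th difference of $y^j$ is $j!$, so $1\in\mathcal P$. The second assertion is symmetric. $\square$

Put $\xi_i=\log\theta(e_i(1))$, $B_i=\ker\xi_i$ and $M_i=\operatorname{Frac}B_i$. Choose $s_i\in\operatorname{Frac}B$ with $\xi_i(s_i)=1$.

**Lemma 3.6.** *There are injective $\mathbb Q$-linear maps $\sigma_1:R[y]\to M_1$ and $\sigma_2:R[x]\to M_2$ such that $\theta(e_i(a))$ fixes $M_i$ pointwise and sends $s_i$ to $s_i+\sigma_i(a)$. Moreover, $\sigma_i(1)=1$, and the image of $\sigma_i$ contains $B_i$.*

*Proof.* The automorphisms $\exp(b\xi_i)$, $b\in B_i$, form an abelian normal subgroup of the centralizer of $\theta(e_i(1))$. Since $\theta$ is an isomorphism, Lemma 3.4 shows that they belong to $\theta(U_i)$. Consequently each $\gamma\in\theta(U_i)$ commutes with all the derivations $b\xi_i$. It therefore fixes $B_i$ pointwise, and $\gamma(s_i)-s_i\in M_i$. This defines an injective additive map $\sigma_i$, which is automatically $\mathbb Q$-linear. The element $\exp(b\xi_i)$ gives the value $b$. $\square$

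**Lemma 3.7.** *The maps $\sigma_1$ and $\sigma_2$ are ring homomorphisms and agree on $R$. Moreover, $\xi_2(\sigma_1(y))=\xi_1(\sigma_2(x))=1$.*

*Proof.* Let $\gamma\in\operatorname{Aut}_KA$ preserve $R[y]$ and send $x$ to $x/\lambda$, where $\lambda\in\mathbb Q^*$. Then $\gamma e_1(a)\gamma^{-1}=e_1(\lambda\gamma(a))$. For $a=1$ this shows that $\theta(\gamma)$ conjugates $\xi_1$ to $\lambda\xi_1$. Hence $\theta(\gamma)$ preserves $M_1$ and sends $s_1$ into $s_1/\lambda+M_1$. It therefore conjugates $s_1\mapsto s_1+f$ to $s_1\mapsto s_1+\lambda\,\theta(\gamma)(f)$, for $f\in M_1$. Comparing the two conjugation formulas, we get
$$\theta(\gamma)(\sigma_1(a))=\sigma_1(\gamma(a)),\qquad a\in R[y].\tag{3.2}$$

Take $\gamma=e_2(mr)$ with $r\in R$ and $m\in\mathbb Z$. Write $\sigma_1(a)=\varphi(s_2)$, where $\varphi$ is a rational function over $M_2$. Then (3.2) becomes
$$\varphi(s_2+m\sigma_2(r))=\sigma_1(a(y+mr)).$$
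The left side is rational in $m$ and the right side is polynomial in $m$, so they agree identically. Differentiating at $m=0$, and writing $a'=da/dy$, we obtain
$$\sigma_2(r)\,\xi_2(\sigma_1(a))=\sigma_1(ra').$$
For $r=1$ this reads $\xi_2(\sigma_1(a))=\sigma_1(a')$. Every $b\in R[y]$ is a derivative, so
$$\sigma_1(rb)=\sigma_2(r)\,\sigma_1(b),\qquad r\in R,\ b\in R[y].$$
In particular, $\sigma_1$ and $\sigma_2$ restrict to the same ring homomorphism on $R$. Also $\xi_2(\bar y)=1$, where $\bar y=\sigma_1(y)$.

It remains to prove that $\sigma_1(y^j)=\bar y^{\,j}$ for $j\ge 1$. By induction on $j$, the difference $z=\sigma_1(y^j)-\bar y^{\,j}$ is killed by $\xi_2$, so $z\in M_1\cap M_2$. Consider the $R$-automorphism
$$\delta:\ x\mapsto x/2,\quad y\mapsto2y.$$
By (3.2), $\theta(\delta)(z)=2^jz$. On the other hand, $\delta\in\operatorname{SL}_2(\mathbb Q)$ is a product of elements of $U_1$ and $U_2$, so $\theta(\delta)$ fixes $M_1\cap M_2$ pointwise. Hence $z=0$. The assertions about $\sigma_2$ are symmetric. $\square$

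**3.3. Proof of Theorem 3.2.** By Lemma 3.7, the maps $\sigma_1,\sigma_2$ extend to a ring homomorphism $\sigma:A\to\operatorname{Frac}B$. We have $\sigma(x)\in s_1+M_1$ and $B_1\subseteq\sigma(R[y])\subseteq M_1$. Therefore $\sigma$ is injective and induces an isomorphism of the fields of fractions.

Identify these fields by means of $\sigma$. Then $\theta$ is the identity on $U_1$ and $U_2$, and $\xi_1=\partial_x$, $\xi_2=\partial_y$. We must show that $\theta$ is the identity on $\operatorname{Tr}A$ and that $B=A$.

*The group $\operatorname{Tr}A$.* A field automorphism commuting with $U_1$ sends $x$ into $x+M_1$ and fixes $R[y]$ pointwise, by the conjugation formula in Lemma 3.4. One that commutes with both $U_1$ and $U_2$ is therefore trivial.

If $\gamma$ multiplies $x$ and $y$ by units of $R$ and fixes $R$, it normalizes both groups. So $\gamma^{-1}\theta(\gamma)$ commutes with both, and $\theta(\gamma)=\gamma$.

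Next let $\gamma$ preserve $R[y]$ and fix $x$. Then $\gamma^{-1}\theta(\gamma)$ commutes with $U_1$, so it has the form $x\mapsto x+f$ with $f\in M_1$. It also commutes with the scaling $x\mapsto2x$, so $f=0$.

These two kinds of automorphisms, together with $U_1$, generate the stabilizer of $R[y]$. By symmetry, $\theta$ is the identity on $\operatorname{Tr}A$. In particular, $B$ is stable under $\operatorname{Tr}A$.

*The algebra $B$.* We have
$$B\subseteq M_1[x]\cap M_2[y]=(\operatorname{Frac}R)[x,y].$$
Since $B$ is stable under rational scalings of $x$ and $y$,
$$B=\bigoplus_{i,j\ge0}I_{ij}\,x^iy^j$$
for certain $\mathbb Q$-subspaces $I_{ij}$ of $\operatorname{Frac}R$. Stability under $\partial_x$ and $\partial_y$ gives $I_{ij}\subseteq I_{i'j'}$ for $i'\le i$, $j'\le j$. Also $I_{00}\subseteq B_1\cap\operatorname{Frac}R\subseteq R$. Hence $B\subseteq A$.

Applying $e_1(ry)$ and $e_2(rx)$, $r\in R$, we get $RI_{10}\subseteq I_{01}$ and $RI_{01}\subseteq I_{10}$. So $I=I_{10}=I_{01}$ is an ideal of $R$, and
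$$B\subseteq R+IA.\tag{3.3}$$
The ideal $I$ is nonzero, because $A$ and $B$ have the same field of fractions. Choose $0\ne b\in I$. Applying $e_1(y^j)$ to $bx$ shows that $by^j\in B$ for all $j\ge0$. Thus $B[y]\subseteq b^{-1}B$. Since $B$ is Noetherian, $y$ is integral over $B$.

Reduce a monic equation for $y$ modulo $IA$. By (3.3), the variable $y$ of $(R/I)[x,y]$ satisfies a monic equation over $R/I$. This forces $I=R$. Hence $B$ contains $R$, $x$ and $y$, and $B=A$.

*The ground fields.* If $f\in A$ is transcendental over $K$, it defines a dominant map to the affine line, so $f-m$ is a nonzero non-unit for some integer $m$. Thus the algebraic closure of $K$ in $A$ is the largest subfield of $A$. The same holds for $L$ and $B$, and the last assertion follows. $\square$

**Corollary 3.8.** *Let $X$ be a geometrically integral affine variety over $L$, and let $n\ge2$. If $\operatorname{Aut}_LX\cong\operatorname{Aut}_K\mathbb A^n_K$, then $L\cong K$ and $X\cong\mathbb A^n_L$. Every automorphism of the group $\operatorname{Aut}_KK[x_1,\dots,x_n]$ is semi-inner on the tame subgroup.*

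**Remark 3.9.** An isomorphism of endomorphism semigroups restricts to their groups of units. So $\operatorname{End}_KR[x,y]$ also determines the ring $R[x,y]$ among affine domains. This includes algebras without $K$-points, which have no endomorphisms with image $K$.

**Example 3.10.** One variable is not enough. Let $R$ be the coordinate ring of the complement of a point in a smooth projective complex curve without nontrivial automorphisms. Then $R^*=\mathbb C^*$. The curve is not rational, so every automorphism of $R[x]$ preserves $R$. Hence $\operatorname{Aut}_{\mathbb C}R[x]=R\rtimes\mathbb C^*$. This group depends only on the vector space $R$, and so it is the same for all such curves.

## 4. ISOMORPHISMS OF CREMONA GROUPS

**Theorem 4.1.** *Let $P/K$ and $F/L$ be finitely generated field extensions. If the groups $\operatorname{Aut}_KP(x,y)$ and $\operatorname{Aut}_LF$ are isomorphic, then there is a field isomorphism $\sigma:P(x,y)\to F$. If $P$ is purely transcendental over $K$, it can be chosen so that $\sigma(K)\supseteq L$.*

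There is now no invariant algebra in which to count linearly independent functions. We construct a replacement by means of the group
$$\Gamma=\operatorname{SL}_3(\mathbb Z[1/2])\subset\operatorname{PGL}_3(\mathbb Q)\subset\operatorname{Aut}\mathbb Q(x,y).$$
It contains the automorphism $u:(x,y)\mapsto(x+1,y)$ as an elementary matrix.

The group $\Gamma$ is an irreducible lattice in $\operatorname{SL}_3(\mathbb R)\times\operatorname{SL}_3(\mathbb Q_2)$ and has property (T). Each subgroup $\Gamma_0$ of finite index therefore has the following properties.

(a) Its abelianization is finite [16, Chapter III].

(b) Each of its normal subgroups is finite or has finite index [16, Chapter IV].

(c) Suppose that $\Gamma_0$ acts on a set, and that a subset $S$ differs from each of its translates by a finite set. Then $S$ differs from an invariant subset by a finite set. This is property FW, a consequence of property (T); see [5].

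**Lemma 4.2.** *Every action of $\Gamma_0$ by automorphisms of a finitely generated abelian group has finite image.*

*Proof.* It suffices to treat homomorphisms to $\operatorname{GL}_N(\mathbb Z)$. The group $\Gamma_0$ contains a power $v=u^k$, $k\ge1$, and a diagonal matrix conjugating $v$ to $v^q$ for some $q\ge2$. Hence the eigenvalues of the image of $v$ are roots of unity, and a power $w$ of this image is unipotent. The matrices $\log w$ and $q\log w$ are conjugate under $\operatorname{GL}_N(\mathbb Z)$, so their entries generate the same subgroup of $\mathbb Q$. This forces $w=1$. The kernel is thus infinite, and (b) applies. $\square$

**Proposition 4.3.** *For every injective homomorphism $\operatorname{Aut}\mathbb Q(x,y)\to\operatorname{Aut}_LF$, the image of $u$ is a translation of $F$.*

*Proof.* We identify $\operatorname{Aut}\mathbb Q(x,y)$ with its image.

*Step 1: growth.* The element $u$ is conjugate to $e_1(y^j)$, by a substitution multiplying $x$ by a power of $y$. By (3.1) and Theorem 2.4, $\omega(u)=O(1/j)$ as $j\to\infty$. So $\omega(u)=0$.

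*Step 2: change of the ground field.* Let $k\subset F$ be the field of elements with finite $\Gamma$-orbit. It is finitely generated over $L$, so a subgroup $\Gamma_0$ of finite index fixes it pointwise. It follows that $k$ is algebraically closed in $F$. Also $k\ne F$, by injectivity. Put $\overline F=F\otimes_k\bar k$. This is a function field over $\bar k$, of some dimension $n\ge1$. Expanding in a basis of $\bar k$ over $k$, we see that

$(*)$ every element of $\overline F$ with finite $\Gamma_0$-orbit lies in $\bar k$.

The norm of $g\in\Gamma_0$ over $\bar k$ is at most a constant times its norm over $L$. Indeed, take a morphism from a projective model of $F$ to a projective model of $k$. Let $H$ be ample on the source, and let $H_0$ be the pullback of an ample class on the base. Up to a constant factor, the degree of $g$ on the generic fibre is
$$gH\cdot H^{n-1}\cdot H_0^{d-n}\le\|g\|\,H^n\cdot H_0^{d-n}.$$
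From now on norms are taken over $\bar k$. The powers of $u$ lying in $\Gamma_0$ still have growth exponent zero.

*Step 3: an invariant set of divisors.* We follow [5]. Regard the prime divisors of a smooth projective model of $\overline F$ as divisorial valuations. A birational map is an isomorphism between dense open subsets, so it changes this set of valuations by a finite set. By (c), the set differs from a $\Gamma_0$-invariant set $S$ of divisorial valuations by finitely many elements. After blowing up, we obtain a smooth projective model $X$ whose prime divisors are the members of $S$ and finitely many others, $D_1,\dots,D_l$.

Consider the nonzero functions with divisor supported on $\bigcup D_i$. They form a $\Gamma_0$-invariant group, which is finitely generated modulo $\bar k^*$. By Lemma 4.2, a subgroup of finite index multiplies each such function by a character. This character has finite image by (a), so the function is constant by $(*)$. Thus the $D_i$ are linearly independent in $\operatorname{Pic}X$.

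The group $\Gamma_0$ also acts on the Albanese variety of $X$, compatibly with the Albanese map. The linear parts of these transformations act faithfully, by left multiplication, on the finitely generated group $\operatorname{End}(\operatorname{Alb}X)$. By Lemma 4.2, a subgroup of finite index acts by translations of $\operatorname{Alb}X$. By (a), a smaller subgroup of finite index acts trivially. Now $(*)$ shows that the Albanese map is constant. Hence $\operatorname{Pic}X$ is finitely generated, and $\operatorname{Pic}X\otimes\mathbb R$ is the space $N^1(X)$ of numerical classes.

*Step 4: linearization.* The group of divisors supported on $S$, modulo principal divisors, is $\operatorname{Pic}X/\langle D_1,\dots,D_l\rangle$. By Lemma 4.2, $\Gamma_0$ acts on it through a finite group. Choose a positive power $v\in\Gamma_0$ of $u$ that acts trivially.

Let $H$ be a very ample divisor on $X$. There is $\varphi\in\overline F^{\,*}$ with $v(H)=H+\operatorname{div}\varphi$ along $S$. The map $\tilde v(f)=\varphi\,v(f)$ is a linear automorphism of the space
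$$W=\{f\in\overline F:\ \operatorname{div}f+H\ge0\text{ along }S\}.$$
Let $0\ne f\in H^0(X,H)$. On $X$ we can write
$$\operatorname{div}(\tilde v^mf)+H=E_m-\sum_ib_{m,i}D_i,$$
where $E_m$ is the image under $v^m$ of the part of $\operatorname{div}f+H$ supported on $S$. The effective divisor $E_m$ is contained in the total transform of $\operatorname{div}f+H$ on $X$. Hence
$$E_m\cdot H^{n-1}\le v^mH\cdot H^{n-1}\le\|v^m\|H^n.$$
Pseudoeffective classes of degree at most one form a bounded subset of $N^1(X)$. So the class of $\sum_i b_{m,i}D_i\sim E_m-H$ has size $O(\|v^m\|)$. Since the $D_i$ are independent, $|b_{m,i}|=O(\|v^m\|)$.

Consequently $f,\tilde vf,\dots,\tilde v^Nf$ lie in $H^0(X,H+b\sum D_i)$, where $b=O(N^\varepsilon)$ for every $\varepsilon>0$. This space has dimension $O(b^n)=o(N)$. It follows that $H^0(X,H)$ lies in a finite-dimensional $\tilde v$-invariant subspace $W_0$ of $W$.

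Choose an eigenvector $w_0\in W_0$, and let $B$ be the $\bar k$-algebra generated by $w_0^{-1}W_0$. It is an affine domain with field of fractions $\overline F$, and $v$ acts on it as a locally finite automorphism.

*Step 5: unipotence.* Let $\Lambda$ be the group generated by the eigenvalues of $v$ on $B$; it is finitely generated. It is exactly the group of eigenvalues of $v$ on $\overline F$. Indeed, the ideal of denominators of an eigenvector in $\overline F$ is $v$-invariant, so it contains an eigenvector. The same argument identifies the group of eigenvalues of $v^q$ on $\overline F$ with $\Lambda^q$.

For some $q\ge2$ the elements $v$ and $v^q$ are conjugate in $\Gamma_0$. Hence $\Lambda=\Lambda^q$, and $\Lambda$ is finite. Replacing $v$ by a power, we may assume that it is unipotent on $B$. It is then a translation of $\overline F$.

*Step 6: descent.* Let $M$ be the fixed field of $v$ in $F$. Its fixed field in $\overline F$ is $\overline M=M\otimes_k\bar k$, and $\overline F=\overline M(\bar s)$ with $v(\bar s)=\bar s+1$. Apply a $k$-linear projection $\bar k\to k$ that fixes $1$. This takes $\bar s$ to an element $s\in F$ with $v(s)=s+1$. Since $s-\bar s\in\overline M$, we have $\overline F=M(s)\otimes_k\bar k$, and so $F=M(s)$.

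Thus $v$ is a translation of $F$. So is $u$, which is conjugate to $v$ by a rational scaling of $x$. $\square$

**Lemma 4.4.** *Let $M/K$ be a field extension, and let $\mathcal N$ be the group of maps $a\mapsto\lambda\gamma(a)$ of $M$, where $\lambda\in M^*$ and $\gamma\in\operatorname{Aut}_KM$. The multiplications $a\mapsto\lambda a$ form the largest abelian normal subgroup of $\mathcal N$.*

*Proof.* They do form an abelian normal subgroup. Suppose that $\lambda\gamma$ lies in some abelian normal subgroup. Its commutator with multiplication by $a\in M^*$ is multiplication by $c_a=\gamma(a)/a$. This commutes with $\lambda\gamma$, so $\gamma(c_a)=c_a$.

Suppose that $\gamma(a)\ne a$. From $\gamma(a+1)=\gamma(a)+1$ we get
$$(c_a-c_{a+1})\,a=c_{a+1}-1.$$
As $a$ is not in the fixed field of $\gamma$, this forces $c_a=c_{a+1}=1$, a contradiction. Hence $\gamma=1$. $\square$

**Proof of Theorem 4.1.** Let $\theta$ be the given isomorphism, and put $P_1=P(y)$. Extension of scalars embeds $\operatorname{Aut}\mathbb Q(x,y)$ in $\operatorname{Aut}_KP(x,y)$. By Proposition 4.3, $F=M(s)$, where $\theta(u)$ fixes $M$ and sends $s$ to $s+1$.

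Apply Lemma 3.4 to both groups. It shows that $\theta$ maps the group of shifts $x\mapsto x+a$, $a\in P_1$, onto the group of shifts $s\mapsto s+b$, $b\in M$. We obtain an additive bijection $\sigma:P_1\to M$ with $\sigma(1)=1$.

The normalizer of the first group of shifts consists of the automorphisms that preserve $P_1$ and send $x$ to a polynomial of degree one over $P_1$. It acts on the shifts as the group $\mathcal N$ of Lemma 4.4 for $P_1/K$. The same holds for $M/L$. Thus $\sigma$ conjugates one group $\mathcal N$ onto the other, and by Lemma 4.4 it conjugates multiplications to multiplications. Since $\sigma(1)=1$, it is a field isomorphism. Extend it by $\sigma(x)=s$.

The stabilizers of $1$ in the two groups $\mathcal N$ are $\operatorname{Aut}_KP_1$ and $\operatorname{Aut}_LM$, so $\sigma$ identifies their fixed fields. If $P$ is purely transcendental over $K$, the first fixed field is $K$. The second contains $L$. $\square$

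**Corollary 4.5.** *Let $K$ have finite transcendence degree over $\mathbb Q$, or be algebraically closed. Let $X$ be a geometrically integral variety over $K$, and let $n\ge2$. Then $X$ is birational to $\mathbb P^n$ over $K$ if and only if $\operatorname{Bir}_KX$ and $\operatorname{Bir}_K\mathbb P^n$ are isomorphic as abstract groups.*

*Proof.* Only the "if" part needs proof. By Theorem 4.1, $K(X)$ is purely transcendental of degree $n$ over a field $\sigma(K)\supseteq K$. This field is isomorphic to $K$ and finitely generated over $K$. Under either hypothesis it is algebraic over $K$. Since $X$ is geometrically integral, $\sigma(K)=K$. $\square$

Section 2.2 makes no essential use of the characteristic. The relation (3.1), however, is useful only because shifts have infinite order. The following case therefore remains open here.

**Problem 4.6.** *Let $K$ be a finite or countable field of positive characteristic, and let $n\ge3$. Does the abstract group $\operatorname{Aut}_KK[x_1,\dots,x_n]$ determine the polynomial algebra among affine domains?*
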